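\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,esint}
\allowdisplaybreaks[4]

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bd}{{\bf d}}
\newcommand{\bh}{{\bf h}}
\newcommand{\bF}{{\bf f}}
\newcommand{\bg}{{\bf g}}
\newcommand{\bw}{{\bf w}}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\fB}{\mathfrak B}
\newcommand{\av}[1]{\Big\langle #1\Big\rangle}

\begin{document}

\title[Global Weak Solutions to Compressible Flow of Liquid Crystals]{Global Weak Solutions to the Three-Dimensional Compressible Flow of Liquid Crystals with Arbitrary Finite-Energy Data}
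\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The compressible flow of nematic liquid crystals with a director of unit length is studied in a bounded domain of $\R^3$. For every adiabatic exponent $\gamma>\frac95$ and all initial data of finite energy, a global weak solution satisfying the energy inequality is constructed. The data need not be small, may contain vacuum, and are subject to no condition on the range of the director. The elastic force is taken in its non-divergence form, and the equations contain no defect measure. The solution is a limit of Ginzburg--Landau approximations, and it agrees with the classical solution as long as the latter exists. The proof shows that elastic energy which concentrates in the limit exerts no force on a viscous compressible fluid.
\end{abstract}

\maketitle

\section{Introduction}

A nematic liquid crystal flows like a fluid while its rod-like molecules keep a preferred local direction. In the simplified form \cite{Lin89} of the Ericksen--Leslie theory \cite{Er,Le}, its compressible motion is described by
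\begin{subequations}\label{e1}
\begin{align}
&\partial_t\rho+\Dv(\rho\bu)=0,\label{e1a}\\
&\partial_t(\rho\bu)+\Dv(\rho\bu\otimes\bu)-\mathcal A\bu+\nabla P(\rho)=-\bF,\label{e1b}\\
&\partial_t\bd+\bu\cdot\nabla\bd=\bh.\label{e1c}
\end{align}
\end{subequations}
The unknowns are the density $\rho\ge0$, the velocity $\bu\in\R^3$ and the director $\bd\in S^2$. The pressure is $P(\rho)=a\rho^\gamma$ with $a>0$, and $\mathcal A=\mu\Delta+(\mu+\lambda)\nabla\Dv$ with $\mu>0$, $2\mu+3\lambda\ge0$. The molecular field and the elastic force are
\begin{equation}\label{hf}
\bh=\Delta\bd+|\nabla\bd|^2\bd,\qquad
\bF=(\nabla\bd)^\top\bh=(\partial_i\bd\cdot\bh)_{1\le i\le3}.
\end{equation}
The elastic and relaxation constants have no influence on the argument and are set to one. For a smooth director, $\bF$ is the divergence of the Ericksen stress:
\begin{equation}\label{stress}
\bF=\Dv\Big(\nabla\bd\odot\nabla\bd-\frac12|\nabla\bd|^2I\Big),\qquad
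(\nabla\bd\odot\nabla\bd)_{ij}=\partial_i\bd\cdot\partial_j\bd .
\end{equation}
We work in a bounded smooth domain $\Omega\subset\R^3$, with the conditions
\begin{equation}\label{ic}
(\rho,\rho\bu,\bd)|_{t=0}=(\rho_0,{\bf m}_0,\bd_0),\qquad
(\bu,\bd)|_{\partial\Omega}=(0,\bd_0).
\end{equation}

For incompressible fluids, Lin and Liu \cite{LL} obtained global weak solutions after replacing the constraint $|\bd|=1$ by a Ginzburg--Landau penalty. With the constraint, the planar problem was solved by Lin--Lin--Wang \cite{LLW} and Hong \cite{Ho}, and Kortum \cite{Ko} justified the planar Ginzburg--Landau limit by concentration-cancellation. In three dimensions, Lin and Wang \cite{LW} constructed weak solutions when $\bd_0$ takes values in a hemisphere. For general data there are solutions with defect measures \cite{La}.

For compressible fluids, local strong solutions and blow-up criteria are due to Huang--Wang--Wen \cite{HWW1,HWW2}. Global solutions were found by Hu and Wu \cite{HW} near equilibrium in critical Besov spaces, and by Li--Xu--Zhang \cite{LXZ} for small energy. Both \cite{HW} and \cite{HWW2} single out the existence of global weak solutions for large data as an open problem in more than one dimension. Such solutions are known in one dimension \cite{DWW} and for the penalized system \cite{LQ,WY}. For \eqref{e1}--\eqref{hf}, the results of Jiang--Jiang--Wang \cite{JJW1,JJW2} need small energy or a restriction on the range of $\bd_0$. The closest work to ours is that of Lin--Lai--Wang \cite{LaiW}, who treated three dimensions with $\gamma>\frac32$ and $\bd_0$ in a hemisphere. The hemisphere condition is still imposed in current work such as \cite{BN}.

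In this paper we prove that \eqref{e1}--\eqref{hf}, \eqref{ic} has a global weak solution for \emph{all} finite-energy data when $\gamma>\frac95$. Apart from its endpoint, this is Lions' range \cite{Lions} for the Navier--Stokes equations. It includes the law $P=\frac12\rho^2$ used in \cite{HW}. The force is the integrable function in \eqref{hf}. We do not claim that \eqref{stress} persists across the singularities of $\bd$; see Remark \ref{rem}.

The hemisphere condition serves to make the gradients of approximate directors converge strongly. Without it, elastic energy can concentrate on thin tubes around curves \cite{Lin99}, and both factors of $\bF$ converge only weakly. We allow this concentration and show that it exerts no force. The reason is the Stokes paradox: a viscous flow with finite dissipation cannot balance a force carried by a curve.

Three difficulties arise. First, tubes of many thicknesses may coexist, and there is no uniform bound on their speed. We therefore treat each tube on its own scales of length and time, and assemble the results by a covering argument. Second, the pressure is not known to be square integrable. We eliminate it by splitting a test field into a solenoidal part and a radial part, and we control the radial part by the monotonicity formula for the director.

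Third, small fast lumps of dense fluid could carry momentum away from a tube without help from viscosity. To exclude this by the H\"older and Sobolev inequalities alone would require $\gamma>3$. We show instead that, during the relevant time interval, these lumps sweep out a set whose projections on the coordinate axes are short. A virial inequality then bounds their kinetic energy, and an iteration over scales closes the estimate.

Section 2 contains three auxiliary lemmas. In Section 3 we formulate the problem and state the main result (Theorem \ref{MT}). Uniform estimates for the approximate solutions are derived in Section 4. Global existence is proved in Section 5, and weak-strong uniqueness in Section 6.

\section{Preliminaries}

We write $A\lesssim B$ for $A\le CB$, and we sum over repeated vector indices. A number is \emph{dyadic} if it is an integer power of $2$. The mean of $v$ over a set $Q$ is $v_Q=\fint_Qv$. The Hardy--Littlewood maximal operators in space and in time are $\cM_x$ and $\cM_t$. Sums over scales always run over dyadic values.

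Fix a radial function $0\le\phi\in C_c^\infty(B_1)$ with $\int\phi=1$ and $\phi>0$ on $\overline{B}_{1/2}$. For a kernel $\phi$ we put $\phi_s=s^{-3}\phi(\cdot/s)$. Since $\phi-\phi_2$ is radial with mean zero, there is $\vartheta\in C_c^\infty(B_2)$ with
\begin{equation}\label{theta}
\phi_s-\phi_{2s}=s^2\Delta\vartheta_s .
\end{equation}

The first lemma is the $L^2$ case of a theorem of Dorronsoro \cite{Do}. Set
$$\osc(v;x,s)=\inf_{l\ \rm affine}\Big(\fint_{B_s(x)}|v-l|^2\Big)^{1/2}.$$

\begin{Lemma}\label{Ldor}
For $v\in H^1(\R^3)$ one has $\sum_ss^{-2}\int\osc(v;x,s)^2dx\lesssim\|\nabla v\|_{L^2}^2$.
\end{Lemma}

\begin{proof}
Let $l$ be the first-order Taylor polynomial of $\phi_s*v$ at $x$. For $|y|\le s$, the function $x\mapsto(v-l)(x+y)$ is obtained from $v$ by the Fourier multiplier
$$e^{i\xi\cdot y}-\hat\phi(s\xi)(1+i\xi\cdot y)=O\big(\min\{s^2|\xi|^2,1\}\big).$$
Now use Plancherel's theorem and $\sum_ss^{-2}\min\{s^4|\xi|^4,1\}\lesssim|\xi|^2$.
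\end{proof}

Next is an elementary trace inequality of Fefferman--Phong type \cite{Fe}, with a logarithmic loss.

\begin{Lemma}\label{Ltr}
Let $Q_0$ be a cube of side $s$. Assign weights $c(Q)\ge0$ to its dyadic subcubes of generation $L$. Suppose that $\sum_{Q\subset Q'}c(Q)\le k\,{\rm side}(Q')$ for every dyadic subcube $Q'$ of generation at most $L$. Then
$$\sum_Qc(Q)|v_Q|^2\lesssim(L+1)^2k\int_{Q_0}\big(|\nabla v|^2+s^{-2}|v|^2\big).$$
\end{Lemma}

\begin{proof}
Let $Q^j$ be the ancestor of $Q$ of generation $j$, and write
$$v_Q=v_{Q_0}+\sum_{j<L}(v_{Q^{j+1}}-v_{Q^j}).$$
By Poincar\'e's inequality, $|v_{Q^{j+1}}-v_{Q^j}|^2\lesssim{\rm side}(Q^j)^{-1}\int_{Q^j}|\nabla v|^2$. So each of the $L+1$ terms has squared $\ell^2(c)$-norm at most $Ck$ times the integral above. The triangle inequality finishes the proof.
\end{proof}

The last lemma is a truncated form of Poincar\'e's homotopy formula.

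\begin{Lemma}\label{Ldec}
Let $A\ge4$, and let $\bg\in C_c^\infty((-4,4)\times B_4;\R^3)$ satisfy $\|\bg\|_{C^3}\le1$. Then
$$\bg(t,y)=\bg_1(t,y)+g_2(t,y)\,y+\bg_3(t,y),$$
where $\bg_1,g_2,\bg_3\in C_c^\infty((-4,4)\times B_{2A})$ and
$$\Dv\bg_1=0,\qquad\|\bg_1\|_{C^2}+\|g_2\|_{L^\infty}\le C_A,\qquad|\bg_3|\lesssim A^{-2}.$$
\end{Lemma}

\begin{proof}
Put $V(t,y)=\int_0^1\tau\,\bg(t,\tau y)\,d\tau$. Then $|V|\lesssim|y|^{-2}$ and
$$\curl(V\times y)=2V+y\cdot\nabla V-y\Dv V=\bg-y\Dv V.$$
Take $\zeta\in C_c^\infty(B_{2A})$ with $\zeta=1$ on $B_A$ and $|\nabla\zeta|\lesssim A^{-1}$. Set $\bg_1=\curl(\zeta V\times y)$, $g_2=\zeta\Dv V$ and $\bg_3=-\nabla\zeta\times(V\times y)$.
\end{proof}

\section{Formulation of the Problem and Main Result}

We assume only that the initial energy is finite:
\begin{equation}\label{data}
0\le\rho_0\in L^\gamma(\Omega),\quad{\bf m}_0=0\text{ on }\{\rho_0=0\},\quad
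\frac{|{\bf m}_0|^2}{\rho_0}\in L^1(\Omega),\quad\bd_0\in H^1(\Omega;S^2).
\end{equation}
The energy and the dissipation are
\begin{align*}
E&=\int_\Omega\Big(\frac12\rho|\bu|^2+\frac{P(\rho)}{\gamma-1}+\frac12|\nabla\bd|^2\Big),\\
D&=\int_\Omega\big(\mu|\nabla\bu|^2+(\mu+\lambda)(\Dv\bu)^2+|\bh|^2\big),
\end{align*}
and $E(0)$ denotes the energy of the data.

\begin{Definition}\label{def}
A triple $(\rho,\bu,\bd)$ is a \emph{global finite-energy weak solution} if the following hold.
\begin{itemize}
\item $0\le\rho\in C_w([0,\infty);L^\gamma)$, $\rho\bu\in C_w([0,\infty);L^{2\gamma/(\gamma+1)})$ and $\bu\in L^2(\R^+;H_0^1)$.
\item $|\bd|=1$, $\bd-\bd_0\in L^\infty(\R^+;H^1_0)\cap C([0,\infty);L^2)$, and the distribution $\bh=\Delta\bd+|\nabla\bd|^2\bd$ belongs to $L^2(\R^+\times\Omega)$.
\item The system \eqref{e1} holds in $\mathcal D'(\R^+\times\Omega)$ with $\bF=(\nabla\bd)^\top\bh\in L^2(\R^+;L^1)$, and the initial values are those in \eqref{ic}. After extension by zero, $(\rho,\bu)$ solves \eqref{e1a} in $\R^3$, also in the renormalized sense.
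\item $E(t)+\int_0^tD\le E(0)$ for almost every $t>0$.
\end{itemize}
\end{Definition}

Our main result is the following.

\begin{Theorem}\label{MT}
Let $\gamma>\frac95$. For all data satisfying \eqref{data} there is a global finite-energy weak solution. If the same data admit a solution that is smooth on $[0,T]\times\overline\Omega$ and has positive density, then every global finite-energy weak solution coincides with it on $[0,T]$.
\end{Theorem}

The solution is obtained from the Ginzburg--Landau system. This is \eqref{e1} for an $\R^3$-valued director, with
\begin{equation}\label{GL}
\bh=\Delta\bd+\varepsilon^{-2}(1-|\bd|^2)\bd,\qquad
\bF=(\nabla\bd)^\top\bh=\Dv(\nabla\bd\odot\nabla\bd-eI),
\end{equation}
where
$$e=\frac12|\nabla\bd|^2+W_\varepsilon(\bd),\qquad W_\varepsilon(\bd)=\frac{(1-|\bd|^2)^2}{4\varepsilon^2}.$$
Its energy $E_\varepsilon$ is $E$ with $e$ in place of $\frac12|\nabla\bd|^2$. We use the following theorem of Wang and Yu \cite[Theorem 2.1]{WY}. See also \cite{LQ} and \cite[Section 4]{LaiW}; in the latter, the hemisphere condition is used only to conclude that $d^3\ge0$.

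\begin{Proposition}\label{PGL}
Let $\gamma>\frac32$ and $\varepsilon>0$. Let $(\rho_0,{\bf m}_0)$ be as in \eqref{data}, and let $\bd_0\in C^\infty(\overline\Omega;\R^3)$ with $|\bd_0|\le1$. Then \eqref{e1}, \eqref{GL}, \eqref{ic} has a global weak solution. Its density is a renormalized solution of \eqref{e1a}, and
$$|\bd|\le1,\qquad\bd\in L^2_{\rm loc}([0,\infty);H^2),\qquad
E_\varepsilon(t)+\int_0^tD\le E_\varepsilon(0)\quad\text{for a.e. }t.$$
\end{Proposition}

Given $\bd_0\in H^1(\Omega;S^2)$, extension and mollification produce smooth maps $\bd_{0,n}\to\bd_0$ in $H^1$ with $|\bd_{0,n}|\le1$. If $\varepsilon_n\to0$ slowly enough, then $\int W_{\varepsilon_n}(\bd_{0,n})\to0$. The existence part of Theorem \ref{MT} is therefore a consequence of the next statement.

\begin{Theorem}\label{TC}
Let $\gamma>\frac95$, and let $\bd_{0,n}$ and $\varepsilon_n$ have these properties. Let $(\rho_n,\bu_n,\bd_n)$ be any corresponding solutions from Proposition \ref{PGL}. Then a subsequence converges weakly to a global finite-energy weak solution.
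\end{Theorem}

\begin{Remark}\label{rem}
The two expressions \eqref{hf} and \eqref{stress} for the force agree wherever $\bd\in L^2_tH^2_x$. The system is written with a non-divergence force in \cite{HWW2,LXZ}, while \cite{HW} and the weak solutions of \cite{LaiW,LW} use \eqref{stress}. For a singular director, \eqref{stress} is an additional stationarity condition. Even for harmonic maps this condition can be lost under weak convergence \cite{DLL}. Whether solutions satisfying it exist for all data is not decided here.
\end{Remark}

\begin{Remark}
The restriction $\gamma>\frac95$ comes from the need for a space-time $L^p$ bound on the density with $p>2$. Smaller exponents, which are admissible for the Navier--Stokes equations \cite{FNP,LZ}, are not covered.
\end{Remark}

\section{Uniform Estimates for the Ginzburg--Landau System}

In this section $(\rho,\bu,\bd)$ is the $n$-th solution in Theorem \ref{TC}. The index $n$ is omitted and is always assumed large. Fix $T_*>0$ and a compact set $\cK\subset(0,T_*)\times\Omega$. Choose $r_0\in(0,1)$ such that $B_{10r_0}(x)\subset\Omega$ whenever $(t,x)\in\cK$. Integrands are extended by zero outside $(0,T_*)\times\Omega$. The constants in $\lesssim$ depend only on the data, the coefficients, $\Omega$, $T_*$ and $\cK$.

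By the energy inequality, $\bF$ is bounded in $L^2(0,T_*;L^1)$. Since $\gamma>\frac95$, we can fix $p$ and $\alpha$ with
$$\max\{2,\gamma\}<p<\min\Big\{\frac{5\gamma}3-1,\frac{4\gamma}3\Big\},\qquad\alpha=\frac{p-2}{p+2}.$$

\begin{Lemma}\label{LG}
The function $G=\rho^p+P(\rho)+\rho|\bu|^2+|\nabla\bu|^2+e+|\bh|^2$ is bounded in $L^1((0,T_*)\times\Omega)$.
\end{Lemma}

\begin{proof}
Only $\rho^p$ is not controlled by the energy inequality. We use the usual pressure estimate \cite{Lions}, \cite[Chapter 7]{NS}, which is valid for $p-\gamma\le\min\{\frac23\gamma-1,\frac\gamma2\}$. It consists in testing \eqref{e1b} with the Bogovskii operator applied to $\rho^{p-\gamma}-(\rho^{p-\gamma})_\Omega$. The only new term is the force. The test field is bounded in $L^\infty(0,T_*;W_0^{1,\gamma/(p-\gamma)})$, and $\gamma/(p-\gamma)>3$. It is thus uniformly bounded, and so is the force term.
\end{proof}

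We begin with two estimates for the director. The first is the monotonicity formula with an $L^2$ tension field, as in \cite{LW}.

\begin{Lemma}\label{Lmon}
Put $\Theta(s)=s^{-1}\int_{B_s(x)}e$. For a.e.\ $t$, if $0<s_1<s_2$ and $B_{s_2}(x)\subset\Omega$, then
\begin{equation}\label{mon}
\Theta(s_1)+\int_{B_{s_2}(x)\setminus B_{s_1}(x)}\frac{|(y-x)\cdot\nabla\bd|^2}{|y-x|^3}dy
\le2\Theta(s_2)+s_2\int_{B_{s_2}(x)}|\bh|^2 .
\end{equation}
\end{Lemma}

\begin{proof}
Let $x=0$, and let $\partial_\nu$ be the radial derivative. Multiplying the last identity in \eqref{GL} by $y$ and integrating over $B_s$ gives
$$\Theta'(s)=\frac1s\int_{\partial B_s}|\partial_\nu\bd|^2+\frac2{s^2}\int_{B_s}W_\varepsilon-\frac1{s^2}\int_{B_s}|y|\,\partial_\nu\bd\cdot\bh .$$
The integral of the last term over $(s_1,s_2)$ is bounded in absolute value by
$$\int_{B_{s_2}}|\nabla\bd||\bh|\le\Theta(s_2)+s_2\int_{B_{s_2}}|\bh|^2.\qedhere$$
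\end{proof}

For dyadic $r\le r_0$, the part of $\nabla\bd$ at scale $r$ is
$$\Gamma_r=(\phi_r-\phi_{2r})*\nabla\bd=r\,(\nabla\vartheta)_r*\Delta\bd .$$
Since $|\bd|\le1$, we have $|\Gamma_r|\lesssim r^{-1}$. The next lemma will show that the scales at which $r|\Gamma_r|$ is small carry little energy. It adapts to \eqref{GL} the div-curl structure of maps into spheres \cite{He,CLMS}, which was used for a similar purpose in \cite{LR}.

\begin{Lemma}\label{Lmax}
Let $0<\kappa<1$ and $M=\sup_{\kappa\varepsilon\le r\le r_0}r^{-1}|\Gamma_r|$. Then
$$\iint_{\cK}M\lesssim\kappa^{-2},\qquad\sum_{r<\kappa\varepsilon}\|\Gamma_r\|_{L^2(\cK)}\lesssim\kappa .$$
\end{Lemma}

\begin{proof}
Put $q=1-|\bd|^2\ge0$, so that $\|q(t)\|_{L^2}\lesssim\varepsilon$. By \eqref{GL}, $\|\Delta\bd\|_{L^2_{t,x}}\lesssim\varepsilon^{-1}$. Hence $\|\Gamma_r\|_{L^2(\cK)}\lesssim r/\varepsilon$, which gives the second estimate. Moreover
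$$\varepsilon^{-2}q=4W_\varepsilon+|\nabla\bd|^2+\bh\cdot\bd-\frac12\Delta|\bd|^2,$$
so $q=O(\varepsilon^2)$ in $L^1(0,T_*;L^1_{\rm loc}(\Omega))$.

Let $J^{ik}=d^k\nabla d^i-d^i\nabla d^k$. Then $\Dv J^{ik}=d^kh^i-d^ih^k$, and direct computation gives
\begin{equation}\label{dc}
\Delta d^i=\Dv(d^kJ^{ik})+\frac32\Dv(q\nabla d^i)-\frac12\Delta(qd^i).
\end{equation}
The last two terms contribute to $\iint_\cK M$ at most
$$C\sum_{r\ge\kappa\varepsilon}\Big(\frac\varepsilon r+\frac{\varepsilon^2}{r^2}\Big)\lesssim\kappa^{-2}.$$
In the first term of \eqref{dc}, write $\bd=(\bd-\bd_B)+\bd_B$ with $B=B_{2r}(x)$. By the Sobolev--Poincar\'e inequality, its convolution with $(\nabla\vartheta)_r$ is bounded at $x$ by a multiple of
$$\frac1r\Big(\fint_B|\bd-\bd_B|^3\Big)^{\frac13}\Big(\fint_B|\nabla\bd|^{\frac32}\Big)^{\frac23}+\fint_B|\bh|
\lesssim\big(\cM_x|\nabla\bd|^{\frac32}\big)^{\frac43}+\cM_x\bh .$$
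The right side is bounded in $L^1(\cK)$ by the maximal theorem.
\end{proof}

We now record where, and at which scales, the director concentrates. Fix dyadic numbers $\Lambda_n\to0$ with $\Lambda_n\ge\varepsilon_n$, and parameters $N\ge1$ and $\delta,\kappa\in(0,1)$. Let $\fB$ be the set of all $z=(t,x,r)$ with $r$ dyadic and
$$(t,x)\in\cK,\qquad\kappa\varepsilon\le r\le\Lambda,\qquad\|\bh(t)\|_{L^2}\le N,\qquad r|\Gamma_r(t,x)|>\delta .$$
Let $\beta$ be the measure on $\fB$ that equals $r^{-2}dx\,dt$ at each scale $r$. Its image under $z\mapsto(t,x)$ is written $d\beta_t(x)\,dt$. To each $z\in\fB$ we attach
$$\ell=|\log_2r|,\qquad T=r\ell^{-5},\qquad I=(t-8T,t+8T),\qquad\langle F\rangle=\fint_IF(t')\,dt'.$$
We call $z$ \emph{typical} if
\begin{equation}\label{typ}
\av{\int_{B_s(x)}G}\le\ell^3s\qquad\text{for all dyadic }s\in[r,2\operatorname{diam}\Omega].
\end{equation}
Up to a constant factor, \eqref{typ} then holds for all $s\ge r$.

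Note that $T/r$ increases with $r$. We shall use Vitali's argument in the following form.
\begin{itemize}
\item[(V)] Fix $c_1,c_2>0$, and consider the cylinders $(t-c_1T,t+c_1T)\times B_{c_2r}(x)$ for $z$ in a subset of $\fB$. There is a finite disjoint subfamily whose doubles contain all the centres $(t,x)$.
\end{itemize}
It is obtained by choosing maximal disjoint families in order of decreasing $r$.

\begin{Lemma}\label{Ltyp}
There is $C_1=C_1(N,\delta)$, independent of $n$, such that
\begin{equation}\label{growth}
\beta_t(B_s(y))\le C_1\min\{s,1\}\qquad\text{for all }y,\ s\text{ and a.e. }t.
\end{equation}
The $\beta$-measure of the set of points that are not typical tends to zero as $n\to\infty$. If $z$ is typical, then
\begin{gather}
\av{\int_{B_s(x)}|\bu|^2}\lesssim\ell^5s^3\qquad(r\le s\le r_0),\label{u2}\\
\int_{t-T}^{t+T}\int_{B_s(x)}G\gtrsim\delta^2sT\qquad(2r\le s\le r_0).\label{low}
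\end{gather}
\end{Lemma}

\begin{proof}
On $\fB$ we have $r^{-2}\le\delta^{-2}|\Gamma_r|^2$. By Plancherel's theorem, the total mass of $\beta_t$ is $O(\delta^{-2})$, and
$$\beta_t(B_s(y))\lesssim\delta^{-2}\int_{B_{3s}(y)}|\nabla\bd|^2+\sum_{r>s}r^{-2}s^3 .$$
Together with \eqref{mon} and $\|\bh(t)\|_{L^2}\le N$, this gives \eqref{growth}.

For fixed $r$ and $s$, Fubini's theorem and \eqref{growth} show that the integral of $s^{-1}\langle\int_{B_s(x)}G\rangle$ over the points of scale $r$ is $O(C_1)$. There are $O(\ell)$ values of $s$ in \eqref{typ}. So the points that are not typical have measure at most $CC_1\sum_{r\le\Lambda}\ell^{-2}$, which tends to zero.

Let $z$ be typical. Poincar\'e's inequality on a chain of balls, ending with one that contains $\Omega$, yields
$$\Big(\fint_{B_s(x)}|\bu|^2\Big)^{1/2}\lesssim\sum_{s\le s'\le2\operatorname{diam}\Omega}\Big(\frac1{s'}\int_{B_{s'}(x)}|\nabla\bu|^2\Big)^{1/2}.$$
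This and \eqref{typ} give \eqref{u2}. Next, by \eqref{e1c}, \eqref{typ} and \eqref{u2},
$$\int_Ir|\partial_t\Gamma_r(t',x)|\,dt'\lesssim\frac T{r^3}\av{\int_{B_{2r}(x)}|\bh|+|\bu||\nabla\bd|}\lesssim\frac{T\ell^4}r=\frac1\ell .$$
Thus $r|\Gamma_r(t',x)|\ge\delta/2$ for all $t'\in I$, and so $\Theta(2r)\gtrsim\delta^2$ at these times. Estimate \eqref{low} follows from \eqref{mon}.
\end{proof}

The next proposition is the main estimate for the fluid. It says that inertia is negligible at typical points. We write $A\lessapprox B$ for $A\le C\ell^CB$, where $C$ depends neither on $n$ nor on $z$.

\begin{Proposition}\label{Pin}
If $z=(t,x,r)$ is typical and $s\in[r,\sqrt r]$ is dyadic, then
\begin{equation}\label{inertia}
\av{\int_{B_s(x)}\rho|\bu|}\lessapprox s^{3-\frac2p},\qquad
\fint_{t-4T}^{t+4T}\int_{B_s(x)}\rho|\bu|^2\lessapprox r^{\frac\alpha4-1}s^3 .
\end{equation}
\end{Proposition}

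\begin{proof}
We may assume $x=0$. By H\"older's inequality and \eqref{typ}, $\langle\int_{B_{8s}}\rho^2\rangle\lessapprox s^{3-4/p}$. With \eqref{u2}, this gives
\begin{equation}\label{mass}
\av{\int_{B_{8s}}\rho+\rho|\bu|}\lessapprox s^{3-\frac2p},
\end{equation}
which contains the first assertion. The second is proved in four steps.

{\bf Step 1: The Set Swept Out by Dense Fluid.}\quad Let $Q_0=(-s,s)^3$ and $k=s^{1+\alpha}$. Consider the dyadic subcubes of $Q_0$ down to a generation $L\lesssim\ell$ whose cubes have side comparable to $s^6$. For such a cube $Q$, of side $\sigma$, take a cutoff $\zeta_Q$ that equals $1$ on $2Q$, is supported in $3Q$, and satisfies $|\nabla\zeta_Q|\lesssim\sigma^{-1}$. Put $m_Q(t')=\int\rho\zeta_Q$. By \eqref{e1a},
\begin{equation}\label{flux}
|m_Q'|\lesssim\sigma^{-1}\int_{3Q}\rho|\bu| .
\end{equation}
Call $Q$ \emph{heavy} if $\sup_Im_Q>k\sigma$. Since $T\le s$, \eqref{mass} and \eqref{flux} give $\sup_Im_{Q_0}\lessapprox s^{3-2/p}$. As $\alpha<1-\frac2p$, the cube $Q_0$ is not heavy. We claim that
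\begin{equation}\label{sweep}
\sum_{Q\text{ maximal heavy}}{\rm side}(Q)\lessapprox s^{1+\alpha}.
\end{equation}

It is enough to sum over the maximal heavy cubes of one side length $\sigma$. Call such a cube \emph{active} at the times in $I_Q=\{t'\in I:m_Q(t')\ge k\sigma/2\}$. Either $I_Q=I$, or $m_Q$ varies by at least $k\sigma/2$ on $I_Q$. In both cases,
\begin{equation}\label{alt}
\sigma\lesssim\sigma\frac{|I_Q|}{|I|}+\frac1k\int_{I_Q}|m_Q'| .
\end{equation}

Fix a time. If a dyadic cube $Q'$ strictly contains an active cube $Q$, then $Q'$ is not heavy and $3Q\subset2Q'$. In particular $\int_{3Q}\rho\lesssim k\sigma$. The cubes $3Q$ have bounded overlap, so also
$$\sum_{Q\subset Q'\text{ active}}\sigma\lesssim k^{-1}m_{Q'}\le{\rm side}(Q').$$
Hence Lemma \ref{Ltr} applies, and gives
\begin{equation}\label{tr}
\sum_{Q\text{ active}}\Big(\sigma|\bu_Q|^2+\int_{3Q}|\nabla\bu|^2\Big)\lessapprox Y:=\int_{3Q_0}\big(|\nabla\bu|^2+s^{-2}|\bu|^2\big).
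\end{equation}
By \eqref{typ} and \eqref{u2}, $\langle Y\rangle\lessapprox s$.

Set $a_Q=(\sigma^2/k)^p\fint_{3Q}\rho^p$. Then $a_Q\gtrsim1$ for active cubes, and
\begin{equation}\label{aQ}
\av{\sum_Qa_Q}\lessapprox k^{-p}\sigma^{2p-3}s .
\end{equation}
For an active cube, $\|\rho\|_{L^{6/5}(3Q)}\lesssim k\sigma^{1/2}a_Q^{1/p}\lesssim k\sigma^{1/2}a_Q^{1/2}$. We split $\bu=\bu_Q+(\bu-\bu_Q)$ in \eqref{flux} and use the Sobolev--Poincar\'e inequality:
$$\frac1k|m_Q'|\lesssim\sigma^{-1/2}a_Q^{1/2}\big(\sigma^{1/2}|\bu_Q|+\|\nabla\bu\|_{L^2(3Q)}\big).$$
Now sum \eqref{alt} over $Q$, and apply the Cauchy--Schwarz inequality with \eqref{tr} and \eqref{aQ}. Since $p>2$, $\sigma\le s$ and $T\le s$, we obtain
\begin{align*}
\sum_Q\sigma&\lessapprox k^{-p}\sigma^{2p-2}s+Tk^{-p/2}\sigma^{p-2}s\\
&\le s^{p(1-\alpha)-1}+s^{p(1-\alpha)/2}=s^{1+2\alpha}+s^{1+\alpha}.
\end{align*}
This proves \eqref{sweep}.

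{\bf Step 2: Kinetic Energy Outside the Heavy Cubes.}\quad Let $Z$ be the union of the heavy cubes. This set does not depend on time. For a cube $Q\not\subset Z$ of generation $L$,
$$\int_Q\rho|\bu|^2\lesssim|\bu_Q|^2\int_Q\rho+\|\rho\|_{L^{3/2}(Q)}\int_Q|\nabla\bu|^2 .$$
The energy bound gives $\|\rho\|_{L^{3/2}(Q)}\lesssim s^{6(2-3/\gamma)}\le s^2\le k$. Neither $Q$ nor any of its ancestors is heavy. So Lemma \ref{Ltr} applies with weight $\int_Q\rho$ on these cubes and weight zero on the others. We find
\begin{equation}\label{out}
\av{\int_{Q_0\setminus Z}\rho|\bu|^2}\lessapprox k\langle Y\rangle\lessapprox s^{2+\alpha}\le r^{\frac\alpha2-1}s^3 .
\end{equation}

{\bf Step 3: Kinetic Energy Inside the Heavy Cubes.}\quad We use test fields for which the convective term has a sign. This device is familiar from the theory of steady flows \cite{FGS,PS}. Take a cutoff $\chi\in C_c^\infty(I)$ with $\chi=1$ on $(t-4T,t+4T)$ and $|\chi'|\lesssim T^{-1}$.

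Let $\bw(y)$ be a Lipschitz field supported in $B_{4s}$, and test \eqref{e1b} with $\chi\bw$. The time derivative contributes $\lessapprox r^{-1}s^2\|\bw\|_{L^\infty}$, by \eqref{mass}. The force contributes $\lessapprox s\|\bw\|_{L^\infty}$ and the viscous term $\lessapprox s^{1/2}\|\nabla\bw\|_{L^2}$, by \eqref{typ}. Since $r\le s$,
\begin{equation}\label{vir}
\Big|\av{\chi\int\rho\bu\otimes\bu:\nabla\bw+P\Dv\bw}\Big|
\lessapprox\frac1r\big(s^2\|\bw\|_{L^\infty}+s^{3/2}\|\nabla\bw\|_{L^2}\big).
\end{equation}
Define
$$\mathsf K(s)=s^{-3}\av{\chi\int_{B_s}\rho|\bu|^2},\qquad\mathsf P(s)=\av{\chi\int P\phi_s}.$$

Let $Z_i$ be the projection of $Z$ on the $i$-th axis. By \eqref{sweep} and $s\le\sqrt r$, we have $|Z_i|\lessapprox r^{\alpha/2}s$. Choose
$$w^i(y)=\zeta(y)\,\big|Z_i\cap(-\infty,y_i)\big|,$$
where $\zeta$ is a cutoff equal to $1$ on $B_{2s}$ and supported in $B_{4s}$. Then $\|\bw\|_{L^\infty}\lessapprox r^{\alpha/2}s$ and $\|\nabla\bw\|_{L^2}\lessapprox r^{\alpha/4}s^{3/2}$. The part of the integrand in \eqref{vir} that does not contain $\nabla\zeta$ is
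$$\zeta\sum_i\big(\rho(u^i)^2+P\big){\bf 1}_{Z_i}(y_i)\ge\rho|\bu|^2{\bf 1}_Z .$$
The remaining part is $\lessapprox r^{\alpha/2}(\rho|\bu|^2+P){\bf 1}_{B_{4s}}$ in absolute value. Adding \eqref{out}, we arrive at
\begin{equation}\label{recK}
\mathsf K(s)\lessapprox r^{\alpha/4}\big(\mathsf K(4s)+\mathsf P(8s)+r^{-1}\big).
\end{equation}

{\bf Step 4: Iteration Over Scales.}\quad Take $\bw=s^2\nabla(\vartheta_s)$ in \eqref{vir}. By \eqref{theta},
\begin{equation}\label{recP}
|\mathsf P(s)-\mathsf P(2s)|\lessapprox\mathsf K(2s)+r^{-1}.
\end{equation}
Both \eqref{recK} and \eqref{recP} hold for all dyadic $s\in[r,\sqrt r]$. For $s>\sqrt r$, \eqref{typ} gives directly $\mathsf K(s)+\mathsf P(s)\lessapprox s^{-2}\le r^{-1}$.

Let $S$ be the maximum of $\mathsf K+\mathsf P$ over dyadic $s\in[r,8\sqrt r]$. Then $\mathsf K(s)\lessapprox r^{\alpha/4}S+r^{-1}$ for all these $s$. Summing \eqref{recP} over $O(\ell)$ scales gives the same bound for $\mathsf P(s)$. For small $r$ the term with $S$ is absorbed, so $S\lessapprox r^{-1}$. Returning to \eqref{recK}, we get $\mathsf K(s)\lessapprox r^{\alpha/4-1}$.
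\end{proof}

We can now show that the force is small near most points of concentration. For $z=(t,x,r)\in\fB$ and $R\ge2$, put
$$\Phi(z,R)=\sup_{\bg}\frac1{RrT}\Big|\iint\bF(t',y)\cdot\bg\Big(\frac{t'-t}T,\frac{y-x}{Rr}\Big)dy\,dt'\Big|,$$
where $\bg$ ranges over the fields in Lemma \ref{Ldec}.

\begin{Proposition}\label{Pforce}
Given $N,\delta,\kappa$ and $\eta>0$, there is an integer $J$ with the following property. For every large $n$ there is $R\in\{2,4,\dots,2^J\}$ such that
$$\beta\{z:\Phi(z,R)>\eta\}\le\eta .$$
\end{Proposition}

\begin{proof}
We shall choose $H\ge1$, then a dyadic $A\ge4$, and then $J$.

{\bf Step 1: Splitting the Test Field.}\quad Let $z$ be typical, $s=Rr$ and $B=B_{2As}(x)$. Set
$$X_1=\av{s^{-3}\int_B|(y-x)\cdot\nabla\bd|^2},\qquad X_2=\big\langle\osc(\bu;x,2As)\big\rangle^2,$$
$$X_3=\av{\frac1{As}\int_BG}.$$
Decompose $\bg$ by Lemma \ref{Ldec}. Since $|\bF|\le G$, the field $\bg_3$ contributes at most $CX_3/A$ to $\Phi$. Since $\bF\cdot(y-x)=\bh\cdot((y-x)\cdot\nabla\bd)$, the radial field contributes at most $C_A(X_1X_3)^{1/2}$.

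For $\bg_1$ we use \eqref{e1b}, in which the pressure drops out. In the viscous term we move both derivatives to the test field and subtract an affine function from $\bu$. This term contributes at most $C_AX_2^{1/2}$. By Proposition \ref{Pin}, the two inertial terms contribute at most
$$C_A\fint_{t-4T}^{t+4T}\int_B\Big(\frac{\rho|\bu|}{sT}+\frac{\rho|\bu|^2}{s^2}\Big)\le C_{A,J}\,\ell^C\big(r^{1-\frac2p}+r^{\frac\alpha4}\big).$$
As $r\le\Lambda_n$, this tends to zero uniformly in $z$. Therefore
\begin{equation}\label{Phi}
\Phi(z,R)\le\frac CAX_3+C_A\big((X_1X_3)^{1/2}+X_2^{1/2}\big)+o(1).
\end{equation}

{\bf Step 2: Square Function Bounds.}\quad Let $\fB'$ be the set of $z\in\fB$ with $\cM_t(\|\bh\|_{L^2}^2)(t)\le H$. By \eqref{growth} and the weak maximal inequality, $\beta(\fB\setminus\fB')\lesssim C_1/H$. For $z\in\fB'$, we apply \eqref{mon} with $s_2=r_0$ and $s_1\to0$:
$$\sum_RX_1(z,R)\le C_A\av{\int_{B_{r_0}(x)}\frac{|(y-x)\cdot\nabla\bd|^2}{|y-x|^3}}\le C_AH .$$
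For $X_2$, note that $\osc(\bu;x,s)\lesssim\osc(\bu;x',2s)$ when $x'\in B_s(x)$. We average over such $x'$ and use \eqref{growth}:
\begin{align*}
\int\sum_RX_2\,d\beta&\le\sum_s\iint\big(\cM_t\osc(\bu;x,s)\big)^2d\beta_t(x)\,dt\\
&\lesssim C_1\sum_ss^{-2}\iint\big(\cM_t\osc(\bu;x',2s)\big)^2dx'\,dt\lesssim C_1 .
\end{align*}
The last inequality follows from the $L^2$ maximal theorem and Lemma \ref{Ldor}. These bounds do not depend on $J$.

{\bf Step 3: Choice of the Scale.}\quad By Step 2, one of the $J$ values of $R$ satisfies $\int_{\fB'}(X_1+X_2)\,d\beta\le C_2/J$, where $C_2=C_2(A,H,C_1)$. Fix this $R$. Then $X_1+X_2\le J^{-1/2}$ on $\fB'$, except on a set of measure at most $C_2J^{-1/2}$.

Apply (V) to the cylinders $I\times B$ with $X_3>H$. By Lemma \ref{LG}, the selected ones satisfy $\sum AsT\lesssim H^{-1}$. Hence $\beta\{X_3>H\}\lesssim C_1/H$ by \eqref{growth}.

Recalling Lemma \ref{Ltyp} and \eqref{Phi}, we conclude that
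$$\Phi(z,R)\le CH/A+C_AH^{1/2}J^{-1/4}+o(1)$$
outside a set of $\beta$-measure at most $CC_1/H+C_2J^{-1/2}+o(1)$. Choosing $H$, $A$ and $J$ large, in this order, completes the proof.
\end{proof}

\section{Global Existence for Arbitrary Finite-Energy Data}

In this section we prove Theorem \ref{TC}. The index $n$ is restored, and $T_*>0$ is arbitrary.

{\bf Step 1: The Director Equation.}\quad By \eqref{e1c}, $\partial_t\bd_n$ is bounded in $L^2(0,T_*;L^{3/2})$. Along a diagonal subsequence, $\bd_n\to\bd$ in $C([0,T_*];L^2)$, and
$$\nabla\bd_n\rightharpoonup\nabla\bd,\qquad\bh_n\rightharpoonup\bh,\qquad\bu_n\rightharpoonup\bu,\qquad\nabla\bu_n\rightharpoonup\nabla\bu\qquad\text{in }L^2_{t,x}.$$
Moreover $|\bd|=1$, and $\bF_n\rightharpoonup\bar\bF$ in the sense of measures. Writing $\bu_n\cdot\nabla\bd_n=\partial_j(u_n^j\bd_n)-\bd_n\Dv\bu_n$, we obtain \eqref{e1c}. In particular $\bh\cdot\bd=0$.

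The identity $\partial_j(\bd_n\times\partial_j\bd_n)=\bd_n\times\bh_n$ also passes to the limit. Testing the limit identity with $\bd\times\varphi$ gives $\bh=\Delta\bd+|\nabla\bd|^2\bd$.

{\bf Step 2: The Fluid Equations.}\quad We use the compactness argument of Lions \cite{Lions}, in the form given in \cite[Section 4]{FNP} and \cite[Chapter 7]{NS}. For renormalized solutions with bounded energy and dissipation, $\gamma>\frac32$ and a fixed initial density, it gives a subsequence such that
\begin{gather*}
\rho_n\to\rho\ \text{ in }L^\gamma_{t,x}\cap C_wL^\gamma,\qquad
\rho_n\bu_n\to\rho\bu\ \text{ in }C_wL^{\frac{2\gamma}{\gamma+1}},\\
\rho_n\bu_n\otimes\bu_n\rightharpoonup\rho\bu\otimes\bu\ \text{ in }\mathcal D',
\end{gather*}
and the limit density is a renormalized solution. Here the force is bounded only in $L^2(0,T_*;L^1)$, so we check the three places where that argument uses the momentum equation.

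The first is the weak equicontinuity of $\rho_n\bu_n$ in time, for which this bound is sufficient. The second is the pressure estimate, proved in Lemma \ref{LG}. The third is the identity for the effective viscous flux. There \eqref{e1b} is tested with $\bw_n=\zeta\nabla\Delta^{-1}({\bf 1}_\Omega b(\rho_n))$, where $\zeta$ is a space-time cutoff and $b$ is a bounded truncation. By the renormalized equation, $b(\rho_n)$ converges in $C_w([0,T_*];L^q)$ for every $q<\infty$. Hence $\bw_n$ converges uniformly to a continuous field $\bw$, and $\iint\bF_n\cdot\bw_n\to\iint\bw\cdot d\bar\bF$. The same term appears when the limit equation is tested with $\bw$, so the force cancels from the identity.

Consequently \eqref{e1a} and \eqref{e1b} hold with $\bar\bF$ in place of $\bF$. The initial and boundary conditions pass to the limit. The energy inequality follows by lower semicontinuity, since the initial energies converge.

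{\bf Step 3: Identification of the Force.}\quad It remains to prove that
\begin{equation}\label{goal}
\bar\bF=(\nabla\bd)^\top\bh .
\end{equation}
Let $\varphi\in C_c^\infty((0,T_*)\times\Omega;\R^3)$ and $\cK=\operatorname{supp}\varphi$. Constants may now depend on $\varphi$, but not on $N,\delta,\kappa,\eta$. Choose dyadic $\Lambda_n\ge\varepsilon_n$ tending to zero so slowly that $\Lambda_n^{-1}\|\bd_n-\bd\|_{L^2_{t,x}}\to0$. Then
\begin{equation}\label{split}
\nabla\bd_n=\phi_{2\Lambda_n}*\nabla\bd_n+V_n,\qquad V_n=\sum_{r\le\Lambda_n}\Gamma_r,
\end{equation}
and the first term converges to $\nabla\bd$ strongly in $L^2(\cK)$.

Fix $N,\delta,\kappa,\eta$, and take $R$ from Proposition \ref{Pforce}. Let $\mathfrak G$ be the set of typical $z\in\fB$ with $\Phi(z,R)\le\eta$. For large $n$ we have $\beta(\fB\setminus\mathfrak G)\le2\eta$. Apply (V) to the cylinders $(t-T,t+T)\times B_{Rr}(x)$ with $z\in\mathfrak G$. Number the selected points $z_i$ so that $r_1\ge r_2\ge\cdots$. By \eqref{low} and Lemma \ref{LG},
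\begin{equation}\label{count}
\sum_iRr_iT_i\lesssim\delta^{-2}.
\end{equation}

Fix a cutoff $\psi\in C_c^\infty((-4,4)\times B_4)$ equal to $1$ on $[-2,2]\times\overline B_2$, and define
$$\psi_i(t,y)=\psi\Big(\frac{t-t_i}{T_i},\frac{y-x_i}{Rr_i}\Big),\qquad
\Psi_n=1-\prod_i(1-\psi_i)=\sum_i\psi_i\prod_{j<i}(1-\psi_j).$$
Then $0\le\Psi_n\le1$, and $\Psi_n(t,x)=1$ whenever $(t,x,r)\in\mathfrak G$ for some $r$. We split
\begin{equation}\label{three}
\bF_n=\Psi_n\bF_n+(1-\Psi_n)(\phi_{2\Lambda_n}*\nabla\bd_n)^\top\bh_n+(1-\Psi_n)V_n^\top\bh_n .
\end{equation}

Consider the first term. Fix $i$ and pass to the rescaled variables that appear in $\psi_i$. The cutoffs of any one scale have supports of bounded overlap. For $m\ge0$, the factors $1-\psi_j$ with $j<i$ and $r_j=2^mr_i$ therefore have a product whose derivatives of orders one to three are $O(2^{-m})$. Here we used that $T_j\ge2^mT_i$. These products take values in $[0,1]$. By Leibniz' rule, $\varphi\psi_i\prod_{j<i}(1-\psi_j)$ is bounded in $C^3$ in the rescaled variables. The definition of $\Phi$ and \eqref{count} now give
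\begin{equation}\label{first}
\Big|\iint\Psi_n\varphi\cdot\bF_n\Big|\lesssim\eta\sum_iRr_iT_i\lesssim\eta\delta^{-2}.
\end{equation}

By \eqref{count}, the support of $\Psi_n$ has measure $\lesssim\delta^{-2}(2^J\Lambda_n)^2$, which tends to zero. Hence $(1-\Psi_n)\phi_{2\Lambda_n}*\nabla\bd_n\to\nabla\bd$ in $L^2(\cK)$. So the second term of \eqref{three}, tested with $\varphi$, converges to $\iint\varphi\cdot(\nabla\bd)^\top\bh$.

We turn to the third term. Since $V_n$ is bounded in $L^\infty_tL^2_x$, the times with $\|\bh_n(t)\|_{L^2}>N$ contribute $O(N^{-1})$. Let $(t,x)\in\cK$ be a point with $\|\bh_n(t)\|_{L^2}\le N$ and $\Psi_n(t,x)\ne1$. For each $r\in[\kappa\varepsilon_n,\Lambda_n]$ there are two possibilities. Either $(t,x,r)\notin\fB$, and then $|\Gamma_r|\le\min\{\delta/r,rM\}$. Or $(t,x,r)\in\fB\setminus\mathfrak G$, and then we use $|\Gamma_r|\lesssim1/r$. Summing the geometric series, we get
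$$|V_n|\lesssim\sum_{r<\kappa\varepsilon_n}|\Gamma_r|+(\delta M)^{1/2}+\Big(\sum_rr^{-2}{\bf 1}_{\fB\setminus\mathfrak G}(t,x,r)\Big)^{1/2}.$$
By Lemma \ref{Lmax} and the definition of $\beta$, the right side has $L^2(\cK)$-norm $\lesssim\kappa+\delta^{1/2}\kappa^{-1}+\eta^{1/2}$.

Combining the three terms and letting $n\to\infty$, we obtain
$$\Big|\iint\varphi\cdot d\bar\bF-\iint\varphi\cdot(\nabla\bd)^\top\bh\Big|
\lesssim\frac\eta{\delta^2}+\eta^{1/2}+\frac{\delta^{1/2}}\kappa+\kappa+\frac1N .$$
Let $\eta\to0$, then $\delta\to0$, and finally $\kappa\to0$ and $N\to\infty$. This proves \eqref{goal}, and with it Theorem \ref{TC}.\qed

\section{Weak-Strong Uniqueness}

We finish the proof of Theorem \ref{MT}. Let $(\rho,\bu,\bd)$ be as in Definition \ref{def}. Let $(\tilde\rho,\tilde\bu,\tilde\bd)$ be a smooth solution with the same data and $\tilde\rho>0$, and let $\tilde\bh$ and $\tilde\bF$ be its molecular field and force. Constants may depend on the smooth solution. Put ${\bf v}=\bu-\tilde\bu$, $\bw=\bd-\tilde\bd$ and
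$$\mathcal E=\int_\Omega\Big(\frac12\rho|{\bf v}|^2+\frac{P(\rho)-P(\tilde\rho)-P'(\tilde\rho)(\rho-\tilde\rho)}{\gamma-1}\Big).$$

For the fluid we follow the relative energy computation of Feireisl--Jin--Novotn\'y \cite{FJN}. One starts from the energy inequality, tests \eqref{e1b} with $\tilde\bu$, and tests \eqref{e1a} with $\frac12|\tilde\bu|^2-\frac{a\gamma}{\gamma-1}\tilde\rho^{\gamma-1}$. The field $\tilde\bu$ is admissible because it is Lipschitz and vanishes on $\partial\Omega$, and $\bF$ is integrable. Keeping the elastic terms, we get
\begin{equation}\label{rel}
\begin{split}
\mathcal E(t)+\Big[\frac12\|\nabla\bd\|_{L^2}^2\Big]_0^t&+\int_0^t\!\!\int\Big(\frac\mu2|\nabla{\bf v}|^2+|\bh|^2\Big)\\
&\le C\int_0^t\mathcal E+\int_0^t\!\!\int\big(\bF\cdot\tilde\bu+\tilde\bF\cdot{\bf v}\big).
\end{split}
\end{equation}

For the director, note that
$$\frac12\|\nabla\bw\|_{L^2}^2=\frac12\|\nabla\bd\|_{L^2}^2-\frac12\|\nabla\tilde\bd\|_{L^2}^2+\int\bw\cdot\Delta\tilde\bd .$$
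The functions $\partial_t\bd$ and $\Delta\bd=\bh-|\nabla\bd|^2\bd$ are integrable, and $\bw$ and $\partial_t\tilde\bd$ vanish on $\partial\Omega$. So the time derivative of the last two terms is
$$\int\big(\partial_t\bd\cdot\Delta\tilde\bd+\Delta\bd\cdot\partial_t\tilde\bd-\tilde\bh\cdot\partial_t\tilde\bd\big).$$
We add its time integral to \eqref{rel}. Using \eqref{e1c}, $\bd\cdot\tilde\bd=1-\frac12|\bw|^2$ and $\bd\cdot\partial_t\tilde\bd=\bw\cdot\partial_t\tilde\bd$, we obtain
$$\mathcal E(t)+\frac12\|\nabla\bw(t)\|_{L^2}^2+\int_0^t\!\!\int\Big(\frac\mu2|\nabla{\bf v}|^2+|\bh-\tilde\bh|^2\Big)\le C\int_0^t\mathcal E+\int_0^t\!\!\int\mathcal R,$$
with
\begin{align*}
\mathcal R={}&(\bh-\tilde\bh)\cdot(\tilde\bu\cdot\nabla\bw)-\tilde\bh\cdot({\bf v}\cdot\nabla\bw)\\
&+|\nabla\tilde\bd|^2\,\bw\cdot\partial_t\bw-\big(|\nabla\bw|^2+2\nabla\bw:\nabla\tilde\bd\big)\,\bw\cdot\partial_t\tilde\bd .
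\end{align*}
Here $\partial_t\bw=\bh-\tilde\bh-{\bf v}\cdot\nabla\bd-\tilde\bu\cdot\nabla\bw$ and $|\bw|\le2$. Therefore
$$|\mathcal R|\lesssim\big(|\bh-\tilde\bh|+|{\bf v}|+|\bw|+|\nabla\bw|\big)\big(|\bw|+|\nabla\bw|\big).$$
By the inequalities of Young, Poincar\'e and Gronwall, $\mathcal E$, $\nabla\bw$ and $\nabla{\bf v}$ vanish on $[0,T]$. The two solutions coincide, and Theorem \ref{MT} is proved.\qed

\end{document}
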